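\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title[Biharmonic hypersurfaces in spheres]{A short proof of the classification of biharmonic hypersurfaces with three distinct principal curvatures in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Fu's theorem that a biharmonic hypersurface with at most three distinct principal curvatures in a space form has constant mean curvature. The classification of the compact proper ones in $\mathbb S^{n+1}$ follows, as does non-existence in $\mathbb E^{n+1}$ and $\mathbb H^{n+1}$. The proof shows that the mean curvature is a function without poles on a compact Riemann surface. It uses no resultants, no computer algebra and no separation of cases by multiplicities. An appendix shows that in spheres the method works for any number of principal curvatures.
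\end{abstract}

\maketitle

\section{Introduction}

A map $\phi$ between Riemannian manifolds is harmonic if its tension field $\tau(\phi)$ vanishes. It is biharmonic if it is critical for
\[
E_2(\phi)=\frac12\int_M|\tau(\phi)|^2v_g,
\]
see \cite{Jiang}. A submanifold is biharmonic if its immersion is, and proper biharmonic if in addition it is not minimal. Much of the subject has been guided by two conjectures, due to B. Y. Chen \cite{Chen} and to Balmu\c{s}, Montaldo and Oniciuc \cite{BMO1}.

\smallskip
{\bf Chen's conjecture}: {\em A Euclidean space contains no proper biharmonic submanifold.}

{\bf BMO conjecture}: {\em A proper biharmonic submanifold of a sphere has constant mean curvature.}
\smallskip

For hypersurfaces $M^n$ in space forms of curvature $c$, the mean curvature was shown to be constant in \cite{BMO1} when there are at most two distinct principal curvatures, and in \cite{BMO2} when $n=3$. Fu \cite{Fu} treated three distinct principal curvatures for $n\ge4$ and deduced the classification of the compact examples in spheres; see also Gupta \cite{Gupta}. Fu's proof derives two polynomial relations, of degrees $9$ and $12$, and eliminates a variable between them. Andronic, Fu and Oniciuc \cite{AFO} computed the resultant with Mathematica. They found that it vanishes identically for multiplicities $1,3,3$ and $c\neq0$, and completed the proof by treating that case separately.

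Recently, Wang \cite{Wang} and Fu, Hong and Yang \cite{FHY} proved that all biharmonic hypersurfaces are minimal when $c\le0$. The case $c=0$ is also due to Abraham, as reported in \cite{FHY}. In spheres, their arguments bound a non-constant mean curvature but do not exclude it. As far as we know, elimination has remained the only route to Fu's theorem there.

In this paper we replace the elimination by a study of points at infinity. Along a gradient line of the mean curvature $H$, the curvatures solve a polynomial differential system. We show that the Zariski closure of the solution has at most four points at infinity, so that it is a curve, and that $H$ has a pole at none of them. Hence $H$ is constant (Theorem \ref{cmc}). The argument is the same for all $c$, all $n\ge3$ and all multiplicities. The classification (Theorem \ref{main}) then follows, as in \cite{Fu,AFO}, from known results on constant mean curvature. The appendix, which is not needed for these theorems, extends the argument to prove the BMO conjecture for hypersurfaces.

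The equations in Lemmas \ref{ode} and \ref{product} are those of \cite{Fu}. We reprove them, the second by a shortened form of Fu's double differentiation. The differential system is continued beyond the hypersurface, in real time, in \cite{FHY,Wang}. Poles of algebraic functions are used by Bibi, Soret and Ville \cite{BSV} for holonomic hypersurfaces in Euclidean space. Examining the invariant varieties of a polynomial vector field at infinity is a classical idea going back to Darboux. The new steps are Lemma \ref{four} and the comparison of pole orders that follows it.

\section{Preliminaries}

Let $M^n$, $n\ge2$, be a connected oriented hypersurface in a space form $R^{n+1}(c)$, with Weingarten operator $A$ and mean curvature $H=\frac1n\operatorname{trace}A$. The Gauss equation is
\[
R(X,Y)Z=c(\langle Y,Z\rangle X-\langle X,Z\rangle Y)+\langle AY,Z\rangle AX-\langle AX,Z\rangle AY.
\]
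On an open dense set the principal curvatures have locally constant multiplicities, and there are smooth local orthonormal frames with $Ae_i=\lambda_ie_i$. Put $\omega_{ij}^k=\langle\nabla_{e_i}e_j,e_k\rangle=-\omega_{ik}^j$. For distinct $i,j,k$, the Codazzi equation reads
\begin{align}
e_i(\lambda_j)&=(\lambda_i-\lambda_j)\omega_{ji}^j,\label{cod1}\\
(\lambda_i-\lambda_j)\omega_{ki}^j&=(\lambda_k-\lambda_j)\omega_{ik}^j.\label{cod2}
\end{align}
With $\Delta=-\operatorname{div}\grad$, the hypersurface is biharmonic exactly when (see \cite{BMO1,BMO2})
\begin{equation}\label{bih}
\Delta H+H|A|^2=ncH,\qquad 2A\grad H+nH\grad H=0.
\end{equation}

As in \cite{Fu,AFO}, we take the case of two principal curvatures as known.

\begin{theorem}[\cite{BMO1}]\label{two}
A proper biharmonic hypersurface of $R^{n+1}(c)$ with at most two distinct principal curvatures has constant mean curvature. In $\mathbb S^{n+1}$ it is an open part of $\mathbb S^n(1/\sqrt2)$ or of $\mathbb S^{n_1}(1/\sqrt2)\times\mathbb S^{n_2}(1/\sqrt2)$, where $n_1+n_2=n$ and $n_1\ne n_2$.
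\end{theorem}

The next two results are used only after $H$ has been proved constant.

\begin{theorem}\label{iso}
Let $M^n\subset\mathbb S^{n+1}$ have constant mean and scalar curvatures. Its principal curvatures are constant in each of the following cases:
\begin{enumerate}
\item $n\ge4$ and there are three distinct principal curvatures at every point \textup{(de Almeida--Brito--Scherfner--Weiss, see \cite[Theorem 3.3]{AFO}; also \cite{CL})};
\item $n=3$, $M^3$ is compact and the scalar curvature is non-negative \textup{(\cite{AB})}.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Cartan}]\label{cartan}
If $M^n\subset\mathbb S^{n+1}$ has three distinct constant principal curvatures, they are $\cot(\varphi+k\pi/3)$, $k=0,1,2$, each with multiplicity $n/3$. In particular, $|A|^2=n(2+3\cot^23\varphi)\ge2n$.
\end{theorem}

We also use three textbook facts (see \cite{Mumford}).
\begin{itemize}
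\item[(F1)] Let $V\subset\mathbb C^N$ be an algebraic set with ideal $I$, and let $W$ be the cone of common zeros of the top-degree forms of the elements of $I$. The lines through $0$ in $W$ are the points at infinity of the projective closure $\overline V$. If they are finite in number, then $\dim V\le1$.
\item[(F2)] A regular map from a projective algebraic set to $\mathbb{CP}^1$ is surjective or has finite image.
\item[(F3)] An irreducible projective curve is the image of a compact Riemann surface, its normalization, with the same function field.
\end{itemize}

\section{Biharmonic hypersurfaces with three distinct principal curvatures in $R^{n+1}(c)$}

\begin{theorem}\label{cmc}
A biharmonic hypersurface of $R^{n+1}(c)$ with at most three distinct principal curvatures at each point has constant mean curvature.
\end{theorem}

Suppose that $H$ is not constant. We work on a small open set on which $H\ne0$, $\grad H\ne0$ and the multiplicities are constant. Put
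\[
\lambda=-\frac n2H,\qquad e_1=\frac{\grad\lambda}{|\grad\lambda|},\qquad f'=e_1(f).
\]
By \eqref{bih}, $e_1$ is a principal direction with $\lambda_1=\lambda$. We complete it to a principal frame, so that $\lambda'\neq0$ and $e_i(\lambda)=0$ for $i\ge2$. The first lemma holds for any number of principal curvatures.

\begin{lemma}\label{ode}
The principal curvature $\lambda$ is simple. Locally $e_1=\grad s$ for a function $s$, and $\lambda$ depends only on $s$. For $i\ge2$ we have $\nabla_{e_i}e_1=a_ie_i$, where
\begin{gather}
\lambda_i'=(\lambda-\lambda_i)a_i,\qquad a_i'=-a_i^2-\lambda\lambda_i-c,\qquad \sum_{i\ge2}\lambda_i=-3\lambda,\label{general}\\
\lambda''+\lambda'\sum_{i\ge2}a_i=\lambda\Big(\lambda^2+\sum_{i\ge2}\lambda_i^2-nc\Big).\label{normal}
\end{gather}
\end{lemma}

\begin{proof}
Put $a_i=\omega_{i1}^i$. Equation \eqref{cod1} gives $\lambda_i'=(\lambda-\lambda_i)a_i$. Since $\lambda'\ne0$, it follows that $\lambda$ is simple. Then \eqref{cod1} with $j=1$ gives $\nabla_{e_1}e_1=0$.

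Let $i,k\ge2$ be distinct. From $[e_i,e_k](\lambda)=0$ we get $\omega_{ik}^1=\omega_{ki}^1$, so \eqref{cod2} yields
\[
(\lambda_i-\lambda_k)\omega_{k1}^i=0,\qquad(\lambda-\lambda_i)\omega_{k1}^i=(\lambda_k-\lambda_i)\omega_{1k}^i.
\]
Thus $\omega_{k1}^i=0$, whether or not $\lambda_i=\lambda_k$, and $\nabla_{e_i}e_1=a_ie_i$. In particular $\nabla e_1$ is symmetric, so $e_1=\grad s$ and $\lambda=\lambda(s)$ locally.

The Gauss equation gives $a_i'+a_i^2=\langle R(e_1,e_i)e_1,e_i\rangle=-c-\lambda\lambda_i$. The last equation of \eqref{general} is $\operatorname{trace}A=-2\lambda$, and \eqref{normal} is the first equation of \eqref{bih}.
\end{proof}

By Theorem \ref{two}, there are exactly two principal curvatures $\alpha\ne\beta$ besides $\lambda$. Let $p,q\ge1$ be their multiplicities. By \eqref{general}, the $a_i$ take corresponding values $a$ and $b$. With $P=pa+qb$ and $\lambda=-\frac13(p\alpha+q\beta)$, we have
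\begin{gather}
\begin{aligned}
\alpha'&=(\lambda-\alpha)a,&\qquad a'&=-a^2-\lambda\alpha-c,\\
\beta'&=(\lambda-\beta)b,& b'&=-b^2-\lambda\beta-c,
\end{aligned}\label{sys}\\
\lambda''+P\lambda'=\lambda(\lambda^2+p\alpha^2+q\beta^2-nc).\label{scalar}
\end{gather}

\begin{lemma}\label{product}
We have $ab+\alpha\beta+c=0$.
\end{lemma}

\begin{proof}
Let $X$ and $Y$ be frame fields belonging to $\alpha$ and $\beta$, respectively. Put
\[
\sigma=\langle\nabla_XY,X\rangle,\qquad\delta=\beta-\alpha,\qquad t=(b-a)/\delta.
\]
We first show that $\sigma=0$. Note that $Y$ annihilates $\lambda,\lambda',\lambda''$. From \eqref{cod1}, $\langle R(X,Y)e_1,X\rangle=0$ and $Y\lambda=0$ we obtain, in this order,
\[
Y\alpha=\delta\sigma,\qquad Ya=t\delta\sigma,\qquad qY\beta=-p\delta\sigma.
\]
As $P=(p+q)a+qt\delta$, these give $YP=q\delta\,Yt$. Applying $Y$ to $-3\lambda'=p(\lambda-\alpha)a+q(\lambda-\beta)b$ and to \eqref{scalar}, we find
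\begin{equation}\label{YP}
(\beta-\lambda)YP=2pt\delta^2\sigma,\qquad\lambda'\,YP=-2p\lambda\delta^2\sigma.
\end{equation}
On the open set where $\sigma\ne0$, it follows that $\lambda't=\lambda(\lambda-\beta)$. Applying $q\delta Y$ to this identity gives $\lambda'\,YP=p\lambda\delta^2\sigma$, which contradicts \eqref{YP}. Hence $\sigma=0$, and by symmetry $\langle\nabla_YX,Y\rangle=0$.

Any other $e_k$ with $k\ge2$ has the same principal curvature as $X$ or $Y$, so \eqref{cod2} gives $\langle\nabla_{e_k}X,Y\rangle=0$. The eigendistributions of $\alpha$ and $\beta$ are therefore parallel on each level set $L$ of $s$, and the sectional curvature of $L$ on $X\wedge Y$ is zero. By the Gauss equations of $L\subset M^n\subset R^{n+1}(c)$, this curvature is $ab+\alpha\beta+c$.
\end{proof}

Fix an integral curve of $e_1$, and let $I\subset\mathbb C[\alpha,\beta,a,b]$ be the ideal of polynomials that vanish along it. Solutions of \eqref{sys} are real analytic, so $I$ is prime. Let $V\subset\mathbb C^4$ be its zero set and let $W$ be the cone in (F1).

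Denote by $D$ the polynomial vector field \eqref{sys}, and by $D_0$ its quadratic part, obtained by putting $c=0$. Clearly $DI\subset I$. If $f\in I$ has top-degree form $f^*$, then $D_0f^*$ is zero or the top-degree form of $Df$. Thus every $D_0^kf^*$ vanishes on $W$. By Taylor's formula, {\em $W$ is invariant under the local complex flow of $D_0$}. By Lemma \ref{product} and \eqref{scalar}, the forms
\[
ab+\alpha\beta\qquad\text{and}\qquad F=D_0^2\lambda+PD_0\lambda-\lambda(\lambda^2+p\alpha^2+q\beta^2)
\]
vanish on $W$.

\begin{lemma}\label{four}
The function $\lambda$ vanishes on $W$, and $W$ lies in the union of the four lines spanned by
\begin{equation}\label{points}
(\alpha,\beta,a,b)=(0,0,1,0),\quad(0,0,0,1),\quad\big(\pm\sqrt{q/p},\,\mp\sqrt{p/q},\,1,\,1\big).
\end{equation}
\end{lemma}

\begin{proof}
We first show that $W$ meets the planes $\Pi_\pm=\{\alpha=\pm\ii a,\ \beta=\pm\ii b\}$ only at $0$. On $\Pi_\pm$ we have $\lambda=\mp\ii P/3$, and $D_0$ is tangent to $\Pi_\pm$, with
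\begin{equation}\label{plane}
D_0a=-a^2-\tfrac13Pa,\qquad D_0b=-b^2-\tfrac13Pb.
\end{equation}
Writing $P_k=pa^k+qb^k$, we get $D_0P=-P_2-\frac13P^2$ and $D_0^2P=2P_3+\frac43PP_2+\frac29P^3$. Hence
\begin{equation}\label{cubic}
F=\mp\tfrac{2\ii}9\,(3P_3+2PP_2)\qquad\text{on }\Pi_\pm.
\end{equation}
This binary cubic is not zero, so the cone $W\cap\Pi_\pm$ contains only finitely many lines. By invariance, $D_0$ is tangent to each of them. On such a line, therefore,
\[
0=aD_0b-bD_0a=ab(a-b).
\]
But $3P_3+2PP_2$ is positive at $(a,b)=(1,0)$, $(0,1)$ and $(1,1)$. So there is no such line.

At a point of $W\setminus\{0\}$, the vectors $(a,\alpha)$ and $(-\beta,b)$ span a single line in $\mathbb C^2$, because $ab+\alpha\beta=0$. This defines a regular map from the projectivization of $W$ to $\mathbb{CP}^1$. We have just shown that it omits $[1:\pm\ii]$. By (F2) its image is finite, so it is constant along the flow of $D_0$. Thus, on $W$,
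\[
0=aD_0\alpha-\alpha D_0a=\lambda(a^2+\alpha^2),\qquad0=bD_0\beta-\beta D_0b=\lambda(b^2+\beta^2).
\]
Since $[1:\pm\ii]$ are omitted, $a^2+\alpha^2$ and $b^2+\beta^2$ have no common zero in $W\setminus\{0\}$. Hence $\lambda=0$ on $W$.

By invariance, $0=3D_0\lambda=p\alpha(a-b)$ on $W$ as well. Together with $p\alpha+q\beta=0$ and $ab+\alpha\beta=0$, this gives \eqref{points}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cmc}]
The function $\lambda$ is not constant on $V$. By Lemma \ref{four} and (F1), $V$ is therefore an irreducible curve. On the normalization of $\overline V$, the functions $\alpha,\beta,a,b$ are meromorphic, $D$ is a meromorphic vector field, and \eqref{sys} and \eqref{scalar} hold with $f'=Df$. Being non-constant, $\lambda$ has a pole. We take all limits at this pole.

The pole lies over one of the points \eqref{points} at infinity. Interchanging $(\alpha,a,p)$ and $(\beta,b,q)$ if necessary, we may assume that $a$ has a pole, of order $N$ say, and that $(\alpha,\beta,a,b)/a$ tends to one of the vectors \eqref{points}. In particular $\lambda/a\to0$, so the pole of $\lambda$ has order $rN$ with
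\[
0<r<1.
\]
By \eqref{sys}, $a'/a^2\to-1$. If $f$ has a pole of order $\rho N$, then $(f'/f)/(a'/a)\to\rho$, that is, $f'\sim-\rho af$. Applying this to $\lambda$ and then to $\lambda'$, we obtain
\[
\lambda'\sim-ra\lambda,\qquad\lambda''\sim r(r+1)a^2\lambda.
\]
Now divide \eqref{scalar} by $a^2\lambda$ and pass to the limit. According as $b/a\to0$ or $b/a\to1$, we get
\[
r(r+1)-pr=0\qquad\text{or}\qquad r(r+1)-(p+q)r=p+q.
\]
So $r=p-1$ or $r=p+q$. Both are integers, which contradicts $0<r<1$.
\end{proof}

We can now prove the main theorem of \cite{Fu}.

\begin{theorem}\label{main}
The compact orientable proper biharmonic hypersurfaces of $\mathbb S^{n+1}$ with at most three distinct principal curvatures are the hypersphere $\mathbb S^n(1/\sqrt2)$ and the Clifford hypersurfaces $\mathbb S^{n_1}(1/\sqrt2)\times\mathbb S^{n_2}(1/\sqrt2)$, where $n_1+n_2=n$ and $n_1\ne n_2$.
\end{theorem}

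\begin{proof}
The listed hypersurfaces have constant $H\neq0$ and $|A|^2=n$, so they satisfy \eqref{bih}. Conversely, let $M^n$ satisfy the hypotheses. By Theorem \ref{cmc}, $H$ is a non-zero constant, and \eqref{bih} gives $|A|^2=n$. The scalar curvature is then the positive constant $n(n-2)+n^2H^2$.

If some point had three distinct principal curvatures, so would a neighborhood of it. They would be constant there by Theorem \ref{iso}, and Theorem \ref{cartan} would give $|A|^2\ge2n$. Hence there are at most two everywhere. By Theorem \ref{two}, $M^n$ is an open part of a listed hypersurface, and by compactness its image is the whole of it.
\end{proof}

\begin{theorem}
Every biharmonic hypersurface of $\mathbb E^{n+1}$ or $\mathbb H^{n+1}$ with at most three distinct principal curvatures is minimal.
\end{theorem}

\begin{proof}
By Theorem \ref{cmc}, $H$ is constant. If $H\ne0$, then \eqref{bih} gives $0<|A|^2=nc\le0$.
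\end{proof}

\begin{remark}
For $n\ge4$, compactness enters only in the last sentence of the proof of Theorem \ref{main}. We thus also recover the local classification \cite[Corollary 3.5]{AFO}. The case $p=q=3$, which is exceptional in \cite{AFO}, plays no special role here.
\end{remark}

\appendix
\section{Any number of principal curvatures in spheres}

In spheres, conserved quantities can take the place of Lemma \ref{product}. This gives the BMO conjecture for hypersurfaces, which is listed as open in \cite{FHY}.

\begin{theorem}
Every biharmonic hypersurface of $\mathbb S^{n+1}$ has constant mean curvature.
\end{theorem}

\begin{proof}
Suppose not, and apply Lemma \ref{ode} with $c=1$. Keep one index $j$ for each distinct principal curvature $\lambda_j\ne\lambda$, and let $p_j$ be its multiplicity. Define $I,V,W,D,D_0$ as in Section 3, now in the variables $v_j=(a_j,\lambda_j)$. As before, $W$ is invariant under $D_0$. A dot denotes the standard complex bilinear product.

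By \eqref{general}, the vectors $u_j=(1,a_j,\lambda_j)$ satisfy $u_j'=(\Omega-a_j)u_j$, where $\Omega(x,y,z)=(y,-x-\lambda z,\lambda y)$ is skew-symmetric. Hence, for distinct $j,k,l$, there are constants such that
\begin{align}
(u_j\cdot u_k)^2&=C_{jk}(u_j\cdot u_j)(u_k\cdot u_k),\label{pair}\\
\det(u_j,u_k,u_l)^2&=C_{jkl}(u_j\cdot u_j)(u_k\cdot u_k)(u_l\cdot u_l)\label{triple}
\end{align}
along the integral curve. Here $C_{jk}<1$, since $u_j$ and $u_k$ are real and not proportional. From \eqref{pair},
\begin{equation}\label{angle}
(v_j\cdot v_k)^2=C_{jk}(v_j\cdot v_j)(v_k\cdot v_k)\qquad\text{on }W.
\end{equation}

{\bf Step 1}: {\em on $W$, $v_j\cdot v_j=0$ implies $v_j=0$.}
Otherwise \eqref{angle} puts a non-zero point of $W$ in one of the subspaces $\Pi_\pm=\{\lambda_k=\pm\ii a_k\text{ for all }k\}$. Formulas \eqref{plane} and \eqref{cubic} hold there for any number of variables, with $P_m=\sum p_ka_k^m$ and $P=P_1$. By \eqref{plane}, $D_0$ differs from $-\sum a_k^2\,\partial/\partial a_k$ by a multiple of the radial field, so the cone $W\cap\Pi_\pm$ is invariant under both fields. Hence $3P_3+2PP_2$ vanishes at $(a_k/(1+ta_k))_k$, identically in $t$. Multiplying by $t^3$ and letting $t\to\infty$ gives $3\nu+2\nu^2=0$, where $\nu=\sum_{a_k\ne0}p_k>0$. This is absurd.

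{\bf Step 2}: {\em $\lambda=0$ on $W$.}
Let $W'\ne\{0\}$ be an irreducible component of $W$, and let $J$ be the set of $j$ with $v_j\not\equiv0$ on $W'$. For $j\in J$, the function $\zeta_j=(a_j+\ii\lambda_j)/(a_j-\ii\lambda_j)$ is regular and non-zero wherever $v_j\ne0$, by Step 1. Equation \eqref{angle} says that $\zeta_j/\zeta_k+\zeta_k/\zeta_j=4C_{jk}-2$, so the ratios $\zeta_j/\zeta_k$ are constant. Each $\zeta_j$ therefore extends to a regular function on the projectivization of $W'$, and is constant by (F2). The flow of $D_0$ keeps a generic point of $W'$ in $W'$, and $D_0\zeta_j=2\ii\lambda\zeta_j$. So $\lambda=0$ on $W'$.

{\bf Step 3}: {\em $V$ is a curve.}
By (F1), it suffices to show that $W'$ is a line. By Step 2, each $v_j$ with $j\in J$ is a multiple of a fixed vector $d_j\ne0$. This settles the case $|J|=1$, so let $|J|\ge2$. By \eqref{angle} and Step 1, the $d_j$ are pairwise independent.

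For distinct $j,k,l\in J$ we have $C_{jkl}=0$, since otherwise the top-degree form of \eqref{triple} would contradict Step 1. Thus the quadratic form $\det(u_j,u_k,u_l)$ belongs to $I$ and vanishes on $W$. At a generic point of $W'$, the $v_j$ with $j\in J$ therefore lie on an affine line missing the origin. That is, $v_j=d_j/\ell(d_j)$ for some linear form $\ell$ on $\mathbb C^2$.

The equation $\lambda=0$ now reads $\sum_Jp_jd_{j2}/\ell(d_j)=0$, where $d_{j2}$ is the second coordinate of $d_j$. The terms have distinct poles and are not all zero. So only finitely many $[\ell]\in\mathbb{CP}^1$ occur, and $W'$ is a line.

{\bf Step 4}: {\em $\lambda$ has no pole on the normalization of $\overline V$.}
Suppose it has one, and let $\tau$ be a coordinate of $v=(v_j)_j$ with the highest pole order there. Then $v/\tau\to w\in W\setminus\{0\}$, $Dv/D\tau\to w$ and $Dv/\tau^2\to D_0(w)$. Hence $D_0(w)=\mu w$, where $\mu=\lim D\tau/\tau^2$. Let $K=\{j:v_j(w)\ne0\}$. Since $\lambda(w)=0$, we get $a_j(w)=-\mu$ for $j\in K$.

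If $\mu=0$, then \eqref{angle} forces $|K|=1$, which contradicts $\lambda(w)=0$. So $\mu\neq0$, and the form $d\tau/D\tau$ has a local holomorphic primitive $s\sim-1/(\mu\tau)$. Thus $Ds=1$. Put
\[
\vartheta=sD,\qquad\varepsilon=s\lambda,\qquad x_j=s\lambda_j,\qquad y_j=sa_j.
\]
For any meromorphic $f\neq0$ we have $\vartheta f/f\to\operatorname{ord}f/\operatorname{ord}s$. As $\varepsilon\to0$ and $\lambda$ has a pole, $\vartheta\varepsilon\sim\rho\varepsilon$ with $0<\rho<1$, and $s=o(\varepsilon)$.

If $j\notin K$, then $v_j$ has no pole, since otherwise \eqref{general} would give $|\vartheta v_j|=o(|v_j|)$. So $\vartheta x_j=O(s)=o(\varepsilon)$. If $j\in K$, then $y_j\to1$ and $x_j$ has a limit $l_j$. By \eqref{general},
\[
(\vartheta+y_j)(y_j-1)=-\varepsilon x_j-s^2,\qquad\vartheta x_j=\varepsilon y_j-x_j(y_j-1).
\]
Comparing leading terms in the first equation gives $(y_j-1)/\varepsilon\to-l_j/(1+\rho)$. The second then gives $\vartheta x_j/\varepsilon\to1+l_j^2/(1+\rho)$.

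Put $m=\sum_Kp_j$ and $S=\sum_Kp_jl_j^2$. Apply $\varepsilon^{-1}\vartheta$ to $\sum p_jx_j=-3\varepsilon$, and multiply \eqref{normal} by $s^2/\lambda$. In the limit,
\[
m+\frac S{1+\rho}=-3\rho,\qquad(\rho-1)(\rho-2)+m(\rho-1)=S.
\]
These give $2\rho^2+m\rho+1=0$, which is impossible for $\rho>0$.

Therefore $\lambda$ is constant on $V$, contrary to $\lambda'\ne0$.
\end{proof}

\end{document}
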